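\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\rbar}{\overline r}
\newcommand{\chibar}{\overline\chi}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fC}{\mathfrak C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bB}{\mathbf B}
\newcommand{\bD}{\mathbf D}
\newcommand{\wot}{\mathbin{\widehat\otimes}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\ds}{\mathrm{ds}}
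\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\WD}{WD}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\begin{document}
\title[A $p$-adic Breuil--M\'ezard formula]{A $p$-adic Breuil--M\'ezard formula for quaternion algebras and other inner forms of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

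\begin{abstract}
We extend the Breuil--M\'ezard functional of a quaternion algebra from Brauer characters to all continuous class functions. Congruences between characters of types, modulo any power of $p$, then give congruences to the same modulus between the trace maps of potentially semistable lifting rings. The result is unconditional, and holds for every prime, every $p$-adic field and every inner form of $\GL_n$. One ingredient is a $p$-integral Jacquet--Langlands transfer of class functions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}

Let $K/\Q_p$ be finite and let $\rhobar$ be an $n$-dimensional mod $p$ representation of $G_K$. The Breuil--M\'ezard conjecture (\cite{BM,EG14,EG}) predicts that relations between the reductions of locally algebraic types are reflected in the special fibres of the potentially semistable lifting rings of $\rhobar$. Gee and Geraghty \cite{GG} stated a version for the non-split quaternion algebra $D$ over $K$. It asks for a functional $\iota_D$ on the Brauer characters of $\cO_D^\times$ with
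\begin{equation}\label{eq:GG}
\iota_D\bigl(\overline\sigma_D(\tau,\lambda)\bigr)=e(R^{\tau,\lambda,\ds}/\varpi)
\end{equation}
for every discrete series inertial type $\tau$ and every weight $\lambda$. Their main theorem derives this from the conjecture for $\GL_2$. Dotto \cite{Dotto} proved the same implication for all central division algebras.

The conjecture for $\GL_2(\Q_p)$ is a theorem (\cite{KisinFM,Pas,HT,Tung3,Tung2}). Results for other groups include weight $\lambda=0$ for $n=2$, $p>2$ (\cite{GK}), and its potentially crystalline analogue for $n=3$, $p\ge5$ (\cite{BLL}). They also include generic tame types in small weight (\cite{LLLM,FLH}), and sufficiently generic $\rhobar$ for $\GL_2(\Q_{p^2})$ (\cite{Mat}; see also the classicality theorem of \cite{Jiang}).

These cases of the conjecture all concern special fibres, and they use the character of a type only on the finitely many classes of order prime to $p$. In this paper we show that the remaining values of the character control the lifting rings modulo higher powers of $p$. We first explain the result for quaternion algebras.

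Let $R^\square$ be the universal lifting ring of $\rhobar$ over a coefficient ring $\cO$. There is a map $\Lambda=\cO[[t_1,\dots,t_\delta]]\to R^\square$ which is a Noether normalisation of all the non-zero rings $R^{\tau,\lambda,\ds}$ at once. Each of these rings has a trace map
\[\Tr^{\tau,\lambda}:R^\square\to R^{\tau,\lambda,\ds}\to\Lambda .\]
This map determines $R^{\tau,\lambda,\ds}$, whose defining ideal is the radical of the form $\Tr^{\tau,\lambda}(fg)$. For a general choice of $\Lambda$, its value at $1$ is the right side of \eqref{eq:GG}. We prove that for all finite families $(\tau_i,\lambda_i)$, all $a_i\in\Qpbar$ and all $f\in R^\square$,
\begin{equation}\label{eq:main}
\Bigl|\sum_i a_i\Tr^{\tau_i,\lambda_i}(f)\Bigr|\ \le\ \sup_{g\in\cO_D^\times}\Bigl|\sum_i a_i\tr\sigma_D(\tau_i,\lambda_i)(g)\Bigr| ,
\end{equation}
where the absolute values are $p$-adic. Thus $\Tr^{\tau,\lambda}(f)$ is the integral of the character of $\sigma_D(\tau,\lambda)$ against an integral measure which does not depend on $(\tau,\lambda)$. For $f=1$ the measure is supported on the classes of order prime to $p$, and this special case is \eqref{eq:GG}.

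The general result is Theorem~\ref{thm:main}. It applies to any compact open subgroup of any inner form of $\GL_n(K)$, with no hypothesis on $p$, $K$ or $\rhobar$. It also replaces the right side of \eqref{eq:main} by a supremum of orbital integrals, which is no larger. One consequence is that the trace maps vary $p$-adically continuously with the Hodge--Tate weights (Corollary~\ref{cor:weights}). This is a local counterpart of the congruences for traces of Hecke operators that come from the Eichler--Selberg formula (\cite{Koike}). We do not know of an earlier result like \eqref{eq:main}, even for $K=\Q_p$.

As in \cite{GG}, we first pass to the split group. A transfer of Brauer characters is no longer enough, and in Section~\ref{sec:JL} we construct a transfer of class functions which preserves $p$-integrality. In Section~\ref{sec:rings} we use the Emerton--Gee stack to reduce to the case that $\rhobar$ is a sum of characters. For such $\rhobar$, the measure is the Hattori--Stallings trace of $f$ on a patched module.

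To compute with this module we must know that it is supported on every component. In Section~\ref{sec:families} we connect components, after a finite base change, to sums of characters. In Section~\ref{sec:patch} we deduce full support for residually induced representations of odd prime dimension $d\ne p$. In Section~\ref{sec:ord} we return to dimension $n$ by taking ordinary parts. Passing through dimension $d$ is what allows $p\mid 2n$.

The use of patching follows \cite{KisinFM,GK,EG14,CEGGPS}. The strategy of connecting to sums of characters and comparing with induced representations comes from \cite{BLGGT}, and the construction of global lifts from Khare and Wintenberger \cite{KW}. Patching for unitary groups at $p=2$ was first carried out by Thorne \cite{Thorne}. The idea of exploiting the self-duality of patched modules is taken from Manning \cite{Manning}; here it yields a form of Ribet's level raising. The theory of ordinary parts is due to Hida and Emerton \cite{Eme}.

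\subsection{Notation}
The prime $p$ is arbitrary. We fix $\Qpbar\cong\mathbb C$. The coefficient field $E\subset\Qpbar$ is finite over $\Q_p$, with integers $\cO$, uniformiser $\varpi$ and residue field $\F$. We take it large enough for the finitely many objects under consideration. Power series over $E$ carry the Gauss norm, and $\|\cdot\|$ is the $p$-adic supremum norm on functions.

Uniformisers correspond to geometric Frobenius elements. The local Langlands correspondence is $\rec$, and the functor $\WD$ is covariant. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $+1$; this is dual to the convention of \cite{GG}. For $\lambda\in(\Z^n_+)^{\Hom(K,\Qpbar)}$, \emph{Hodge type $\lambda$} means that the $\kappa$-labelled weights are the $\lambda_{\kappa,i}+n-i$.

From now on $D$ is any central simple $K$-algebra of degree $n$, $G=D^\times$, and $J\subset G$ is a compact open subgroup. We put $\bK=\GL_n(\cO_K)$ and
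\[\delta=n^2+[K:\Q_p]\,n(n-1)/2 .\]
The algebraic representation of highest weight $\lambda$ is $W_\lambda$. The character of a representation $V$ is $\chi_V$, and $\chi_\lambda=\chi_{W_\lambda}$. An element is \emph{$p$-regular} if it has finite order prime to $p$.

\section{A $p$-adic Jacquet--Langlands correspondence for class functions}\label{sec:JL}

\subsection{Types}
A \emph{type} $\ft$ is the isomorphism class of $(r|_{I_K},N)$ for an $n$-dimensional Weil--Deligne representation $(r,N)$. Its \emph{inertial type} is $r|_{I_K}$. Each type is the type of some $\bigoplus_i\rec(\pi_i)$, with $\pi_i$ a unitary discrete series of $\GL_{n_i}(K)$. If the index of $D$ divides every $n_i$, let $\pi_\ft$ be the parabolic induction to $G$ of the Jacquet--Langlands transfers of the $\pi_i$. Otherwise put $\pi_\ft=0$. The restriction $\pi_\ft|_J$ depends only on $\ft$. If $G=\GL_n(K)$, it is also the restriction of any irreducible generic representation of type $\ft$.

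Let $\cC(J)$ be the space of finite sums $\Phi=\sum_\lambda\phi_\lambda\chi_\lambda$, where the $\phi_\lambda:J\to\Qpbar$ are locally constant class functions. By Zariski density, $\Phi$ determines the $\phi_\lambda$. Giving $J$ volume one, we set
\[m(\Phi;\ft,\lambda)=\tr\int_J\phi_\lambda(g^{-1})\,\pi_\ft(g)\,dg .\]
This vanishes for almost all $(\ft,\lambda)$. For a smooth representation $\sigma$ we have
\[m(\chi_{\sigma\otimes W_\lambda};\ft,\lambda)=m(\sigma,\ft):=\dim\Hom_J(\sigma,\pi_\ft).\]

We use two properties of the Schneider--Zink types (\cite{SZ}, \cite[Theorem 3.7]{Shotton}). For each $\ft$ there is a virtual representation $\sigma_\ft$ of $\bK$ such that $m(\sigma_\ft,\cdot)$ is the indicator function of $\ft$. If $N=0$, then $\sigma_\ft$ may be taken to be an irreducible representation.

\subsection{Orbital integrals}
If $s\in G$ is semisimple, its centraliser $G_s$ is an inner form of a group $\prod_i\GL_{n_i}(L_i)$. We give $G_s$ the Haar measure compatible with the one for which $\prod_i\GL_{n_i}(\cO_{L_i})$ has volume one. Put
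\[O_s(\Phi)=\sum_x\frac{\Phi(x)}{\vol(J\cap G_x)},\qquad \|\Phi\|_\orb=\sup_s|O_s(\Phi)|,\]
where $x$ runs over the finitely many conjugacy classes of $J$ which are $G$-conjugate to $s$. For locally constant $\Phi$, this is the usual orbital integral of $\Phi\,dg$.

In an inner form of $\GL_a(L)$ of index $b$, a maximal compact subgroup has volume $\prod_{i\le a,\ b\nmid i}(q_L^i-1)^{-1}$. So each $\vol(J\cap G_x)^{-1}$ is an integer, and
\[\|\Phi\|_\orb\le\|\Phi\|.\]

\begin{lem}\label{lem:germ}
Let $f\in C_c^\infty(\GL_n(K))$. There is a locally constant class function $\phi$ on $\bK$ with the same orbital integrals as $f$ at all regular semisimple elements of $\bK$. If $|O_s(f)|\le1$ for all semisimple $s\in\bK$, we can take $\|\phi\|\le1$.
\end{lem}

\begin{proof}
The space of characteristic polynomials of elements of $\bK$ is profinite, and we may multiply by indicator functions of its open and closed subsets. So it suffices to match the orbital integrals over a neighbourhood of the characteristic polynomial of a given semisimple $s\in\bK$.

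Let $H$ be the centraliser of $s$, with Lie algebra $\mathfrak h$. After conjugating $s$, we may assume that $\bK\cap H$ is maximal compact in $H$. The classes with the characteristic polynomial of $s$ are those of $s(1+Y)$, where $Y$ runs over the nilpotent orbits of $\mathfrak h$. By the Shalika germ expansion, it suffices to match the integrals over these finitely many classes.

Let $\xi\in C_c^\infty(\mathfrak h)$ be $(\bK\cap H)$-invariant. Two elements of $H$ close to $s$ can be conjugate only by an element of $H$. So for large $c$ there is a locally constant class function $\phi_{\xi,c}$ on $\bK$ with
\[\phi_{\xi,c}\bigl(s(1+p^{2c}X)\bigr)=\xi(X)\qquad(X\in\operatorname{supp}\xi),\]
vanishing off the $\bK$-conjugates of these elements. By homogeneity, its integral over the class of $s(1+Y)$ is $p^{-cd_Y}\mu_Y(\xi)$. Here $\mu_Y$ is the nilpotent orbital integral, and $d_Y$ is the dimension of the orbit over $\Q_p$.

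Let $\xi_0$ be the indicator function of $\mathfrak h\cap M_n(\cO_K)$. The $\mu_Y$ are linearly independent, so for $Y\ne0$ we can choose $\xi_Y$ with $\mu_{Y}(\xi_Y)=1$ and $\mu_{Y'}(\xi_Y)=0$ for $Y'\ne Y$. Fix a large $c_0$. For suitable constants $b_Y$, independent of $c$, the function
\[O_s(f)\,\phi_{\xi_0,c_0}+\sum_{Y\ne0}b_Y\,p^{cd_Y}\phi_{\xi_Y,c}\]
has the required integrals. The sum over $Y\neq0$ tends uniformly to zero as $c\to\infty$, which gives the bound.
\end{proof}

\begin{thm}\label{thm:JL}
For each $\Phi\in\cC(J)$ there is $\Phi^*\in\cC(\bK)$ such that:
\begin{enumerate}
\item $m(\Phi^*;\ft,\lambda)=m(\Phi;\ft,\lambda)$ for all $\ft$ and $\lambda$;
\item if $\|\Phi\|_\orb\le1$, then $\|\Phi^*\|\le1$;
\item if $\Phi$ vanishes on $p$-regular elements, then so does $\Phi^*$.
\end{enumerate}
\end{thm}

\begin{proof}
Say that semisimple elements $s\in\GL_n(K)$ and $s'\in G$ match if they have the same characteristic polynomial. By \cite{DKV}, each $\phi_\lambda$ has a transfer $\phi_\lambda^*\in C_c^\infty(\GL_n(K))$. Its orbital integral at a regular semisimple $s$ is $O_{s'}(\phi_\lambda)$ times the Kottwitz sign of $G$ if $s$ matches $s'$, and is zero if $s$ matches nothing. By Lemma~\ref{lem:germ} we may take $\phi^*_\lambda$ to be a class function on $\bK$.

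Put $\Phi_1=\sum\phi_\lambda^*\chi_\lambda$. The Weyl integration formula and the Jacquet--Langlands character identity give (1) for $\Phi_1$. By \cite[\S3, Proposition 2]{Kott}, the matching of orbital integrals extends to all semisimple $s$, with a sign depending only on $s$. Since $\chi_\lambda(s)=\chi_\lambda(s')$, we see that $O_s(\Phi_1)$ is $\pm O_{s'}(\Phi)$ or zero.

If $s\in\bK$ is $p$-regular, then $\cO_K[s]$ is a product of unramified valuation rings, so all $s$-stable lattices are isomorphic. Hence $O_s(\Phi_1)=\Phi_1(s)$, which gives (3) for $\Phi_1$.

Suppose that $\|\Phi\|_\orb\le1$. Choose a locally constant class function $\Phi_2$ with $\|\Phi_1-\Phi_2\|\le1$. Then $\|\Phi_2\|_\orb\le1$. Lemma~\ref{lem:germ} gives a locally constant $\Phi_3$ with $\|\Phi_3\|\le1$ and the same regular orbital integrals as $\Phi_2$. All characters and all semisimple orbital integrals vanish on $\Phi_3-\Phi_2$. So we can take $\Phi^*=\Phi_1-\Phi_2+\Phi_3$.
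\end{proof}

\section{Lifting rings and their traces}\label{sec:rings}

\subsection{Lifting rings}\label{ss:rings}
Let $R^\square$ be the universal lifting ring of $\rhobar:G_K\to\GL_n(\F)$. Let $R^{\tau,\lambda}$ be its potentially semistable quotient of inertial type $\tau$ and Hodge type $\lambda$. We use the following facts from \cite{KisinPST,BG,Allen}; see also \cite[\S4]{Dotto}.
\begin{enumerate}
\item[(a)] The ring $R^{\tau,\lambda}$ is reduced, $\cO$-flat and equidimensional of relative dimension $\delta$. Its generic fibre carries a family of Weil--Deligne representations which is versal at every closed point.
\item[(b)] Each irreducible component has a generic type. Suppose that the Frobenius semisimplification of $\WD(\rho_x)$ corresponds to a generic representation. Then $x$ is a regular point, and its type is the generic type of its component.
\item[(c)] The potentially crystalline quotient is a union of components, and its generic fibre is regular.
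\end{enumerate}
If $p\nmid n$, unramified twisting gives the same facts with the determinant fixed to be $\psi$, and with $\delta-1$ in place of $\delta$. We denote these rings by $R^{\tau,\lambda,\psi}$.

Let $R^{\ft,\lambda}$ be the reduced quotient of $R^{\tau,\lambda}$ given by the components of generic type $\ft$.

\begin{defn}
For $\Phi\in\cC(J)$, define a $\delta$-dimensional cycle
\[\cyc(\Phi)=\sum_{\ft,\lambda}m(\Phi;\ft,\lambda)\,[\Spec R^{\ft,\lambda}/\varpi].\]
A \emph{normalisation} is a local map $\Lambda=\cO[[t_1,\dots,t_\delta]]\to R^\square$ over which every $R^{\ft,\lambda}$ is finite. Given one, put
\[\Tr_\Phi=\sum_{\ft,\lambda}m(\Phi;\ft,\lambda)\Tr_{R^{\ft,\lambda}/\Lambda}:R^\square\to\Lambda[1/p].\]
\end{defn}

Each trace is taken over the fraction field of $\Lambda$, and has values in $\Lambda$ because $\Lambda$ is normal. Normalisations exist, since all the special fibres lie in one closed subset of dimension $\delta$ (\cite[\S8.3]{EG}).

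\subsection{Marked rings}
A \emph{marked ring} is a pair $(\cA,z)$. Here $\cA$ is a reduced, $\cO$-flat, one-dimensional complete Noetherian local $\cO$-algebra of residue characteristic $p$, and $z\in\cA[1/p]$ is an $E$-valued function on the finite set $\Spec\cA[1/p]$.

A \emph{coefficient ring} is an $\cO$-subalgebra $C\subset\cA$ which is a complete discrete valuation ring with uniformiser $\varpi$ and the same residue field as $\cA$. Then $\cA$ is finite free over $C$. A \emph{separable extension} is a flat local map $\cA\to\cA'$ of such rings, with $\fm_\cA\cA'=\fm_{\cA'}$, whose residue field extension is separable (but not necessarily algebraic). Separable extensions are formally smooth.

The \emph{degree} of $(\cA,z)$ is
\[\Tr_{\cA/C}(z)=\sum_{\mathfrak q}z(\mathfrak q)\operatorname{length}\bigl(\cA/(\mathfrak q,\varpi)\bigr),\]
the sum being over the minimal primes. It is unchanged by separable extensions. We call $(\cA,z)$ \emph{integral} if $\Tr_{\cA'/C}(z\cA')\subset C$ for every separable extension $\cA'$ of $\cA$ and every coefficient ring $C$ of $\cA'$.

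\begin{lem}\label{lem:descent}
If $\cA\to\cA_1$ is a separable extension, then $(\cA,z)$ is integral if and only if $(\cA_1,z)$ is.
\end{lem}

\begin{proof}
Only descent needs proof. Let $\cA'$ and $C$ be given, and let $k,k_1,k'$ be the residue fields of $\cA,\cA_1,\cA'$. The localisation $k''$ of $k_1\otimes_kk'$ at a minimal prime is a field, separable over $k_1$ and $k'$. Lift $k'\to k''$ to a map $C\to C''$ of Cohen $\cO$-algebras, and put $\cA''=\cA'\otimes_CC''$.

By formal smoothness, $\cA_1\to k''$ lifts to an $\cA$-algebra map $\cA_1\to\cA''$. This map is flat by the fibre criterion, so it is a separable extension. Hence $\Tr_{\cA'/C}(z\cA')\subset C[1/p]\cap C''=C$.
\end{proof}

Fix $\Phi$, and a finite set $\Sigma$ of pairs $(\tau,\lambda)$ containing all those which underlie a pair with $m(\Phi;\ft,\lambda)\ne0$. Let $R^\Sigma$ be the image of $R^\square$ in $\prod_\Sigma R^{\tau,\lambda}$. Let $z_\Phi$ be the function on its minimal primes which takes the value $m(\Phi;\ft,\lambda)$ on the components of $R^{\ft,\lambda}$. Each minimal prime $\fp$ of $R^\Sigma/\varpi$ gives a marked ring $(\widehat{R^\Sigma_\fp},z_\Phi)$, whose degree is the coefficient of $\fp$ in $\cyc(\Phi)$. We call these \emph{the marked rings of $\rhobar$}.

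\begin{lem}\label{lem:Lambda}
If the marked rings of $\rhobar$ are integral, then $\Tr_\Phi(R^\square)\subset\Lambda$ for every normalisation.
\end{lem}

\begin{proof}
Let the $x_j$ generate the maximal ideal of $R^\Sigma$. Introduce variables $s_{ij}$, and map $\Lambda'=\Lambda[[s]]$ to $R'=R^\Sigma[[s]]$ by $t_i\mapsto t_i+\sum_js_{ij}x_j$. This map is finite.

As $\F$ is perfect, the module of continuous differentials of $R^\Sigma/\fp$ has rank $\delta$. It is generated by the $dx_j$, so it is generically generated by the $dt_i+\sum_js_{ij}dx_j$. Therefore $R'/\fp R'$ is generically separable over $\Lambda'/\varpi$.

Let $C_0$ be the completed local ring of $\Lambda'$ at $(\varpi)$. Then $R'\otimes_{\Lambda'}C_0$ is a product of separable extensions of the $\widehat{R^\Sigma_\fp}$. By Hensel's lemma, each factor has a coefficient ring which is finite \'etale over $C_0$. So for $f\in R^\square$,
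\[\Tr_{R'/\Lambda'}(z_\Phi f)\in\Lambda'[1/p]\cap C_0=\Lambda'.\]
Finally, the $s_{ij}$ form a regular sequence on each $R^{\ft,\lambda}[[s]]$, which is therefore free over $\Lambda'$ at the prime $(s)$. So this trace specialises to $\Tr_\Phi(f)$ at $s=0$.
\end{proof}

\begin{prop}\label{prop:stack}
There are finitely many direct sums of characters $\rhobar_i:G_K\to\GL_n(\F)$ with the following property. Every marked ring of every $\rhobar$ is joined to a marked ring of some $\rhobar_i$ by a chain of separable extensions, in either direction.
\end{prop}

\begin{proof}
Let $\mathcal X$ be the Emerton--Gee stack, and let $\cY$ be the union of its potentially semistable substacks indexed by $\Sigma$. By \cite[\S4.8, Theorem 6.5.1]{EG}, $\cY$ is a flat $p$-adic formal algebraic stack of finite type with versal rings $R^\Sigma$. Its underlying reduced stack is a union of irreducible components of $\mathcal X_{\rm red}$. Each of the finitely many components of $\mathcal X_{\rm red}$ contains an upper triangular representation. It therefore contains the semisimplification of that representation (\cite[Theorem 6.6.3]{EG}), and these are the $\rhobar_i$.

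Let $\Spf A\to\cY$ be a smooth cover; the ring $A$ is reduced. The universal $(\varphi,\Gamma)$-module is overconvergent \cite{Porat}. So, by \cite[Theorem 5.2.4]{EGH}, it gives a family of Weil--Deligne representations on each irreducible component of the rigid generic fibre of $A$. Each component thus has a Hodge type and a generic type, and $z_\Phi$ is defined on the minimal primes of $A$. It is compatible with smooth maps and with completions, since these are flat. Every generic point $\xi$ of $\Spec A/\varpi$ now gives a marked ring.

If $\xi$ and $\xi'$ lie over the same component of $\mathcal X_{\rm red}$, their marked rings have a common separable extension. It comes from a generic point of the special fibre of $\Spf A\times_\cY\Spf A$.

If $y$ is a closed point over $\rhobar$, then $\widehat A_y$ and $R^\Sigma$ are both versal, so they have a common formally smooth extension. Moreover $A/\varpi\to\widehat A_y/\varpi$ is regular. So each marked ring of $\rhobar$ is joined to that of some $\xi$ specialising to $y$, and every such $\xi$ occurs. Applying this to $\rhobar$, and then to the $\rhobar_i$ on the resulting component, proves the proposition.
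\end{proof}

\section{Families of semistable representations}\label{sec:families}

In this section the dimension is $d$. A \emph{path} is the affinoid algebra $A$ of a domain containing $0$ and $1$, obtained from the closed unit disc by removing finitely many open discs. It is an integral domain, and we write $s$ for its coordinate.

\begin{lem}\label{lem:path}
Let $C_i$ be finitely many complete algebraically closed extensions of $E$, with value group $p^\Q$ and residue field $\overline\F_p$. Let $a_i\in C_i\setminus\{0,1\}$. Then there is a path $A$ such that each $s-a_i$ is a unit in $C_i\wot A$.
\end{lem}

\begin{proof}
We may ignore the $a_i$ with $|a_i|>1$. For the others, the hypothesis on $C_i$ gives an element $b_i$, algebraic over $E$, with
\[|a_i-b_i|<\min(|a_i|,|a_i-1|).\]
Remove the open discs of this radius about the conjugates of $b_i$.
\end{proof}

\subsection{Modifications}
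Let $X$ be the Fargues--Fontaine curve of $\mathbb C_p^\flat$, base changed from $\Q_p$ to $E$. We recall from \cite{FF} that $X$ is regular of dimension one and that $H^0(\cO_X)=E$. Its non-empty proper open subsets are spectra of principal ideal domains, and its residue fields $C_y$ at closed points are as in Lemma~\ref{lem:path}. Vector bundles are classified by their Harder--Narasimhan polygons, and line bundles of degree $\ge0$ have no $H^1$. Global sections of coherent sheaves are naturally Banach spaces.

For a path $A$, define a quasi-coherent sheaf of algebras on $X$ by
\[\cO_{X,A}(X\setminus Z)=\varinjlim_c H^0(\cO_X(cZ))\wot_EA,\]
for $Z$ finite, and put $\cF_A=\cF\otimes\cO_{X,A}$. The functor $\wot A$ is exact on Banach spaces. Apply it to the \v Cech complexes with bounded poles for a cover by the complements of two points. For a vector bundle $\cF$, we obtain
\begin{equation}\label{eq:coh}
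H^0(\cF_A)=H^0(\cF)\wot A,\qquad H^1(\cF)=0\ \Rightarrow\ H^1(\cF_A)=0 .
\end{equation}
By exactness, the first formula also holds for torsion sheaves.

Write $\bB=B_{\rm dR}^+$ and $\bB_A=\varprojlim_k(\bB/t^k)\wot_{\Q_p}A$. Let $\infty\subset X$ be the usual finite set, along which the completed ring is $\bB_E$. Let $\mu=(\mu_1\le\dots\le\mu_d)$ be effective divisors supported on $\infty$, and let $t^\mu$ be the corresponding diagonal matrix. A map $\cF_A\to\cE_A$ between bundles of rank $d$ has \emph{type $\mu$} if it is an isomorphism away from $\infty$ and its matrix at $\infty$ lies in $\GL_d(\bB_A)t^\mu\GL_d(\bB_A)$. Two maps $\cF\to\cE$ are \emph{homotopic} if they are joined by a finite chain of maps of type $\mu$ over paths.

\begin{prop}\label{prop:homotopy}
Let $\cE=L_1\oplus\dots\oplus L_d$ be a sum of line bundles of non-decreasing degrees, and put $\cE_j=\bigoplus_{i\ge j}L_i$. Let $f_0,f_1:\cF\to\cE$ be maps. Suppose that for every $j$, the maps $f_a^{-1}(\cE_j)\to\cE_j$ have type $(\mu_j,\dots,\mu_d)$, and $f_0^{-1}(\cE_j)\cong f_1^{-1}(\cE_j)$. Then $f_0$ and $f_1$ are homotopic.
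\end{prop}

\begin{proof}
Any $c\in E^\times$ is joined to $1$ by the unit $1-s+sc$ of a suitable path. This settles the case $d=1$, and we argue by induction. After twisting $\cE$, we may assume that $\mu_1=0$.

Identify both $f_a^{-1}(\cE_2)$ with a single bundle $\cF'$, embedded by $\iota_a:\cF'\to\cF$. Write $f_a=(\pi_a,g_a)$ according to $\cE=L_1\oplus\cE_2$. The cokernels of $f_a$ and $g_a\iota_a$ have the same length, so $\pi_a$ is surjective.

Consider any exact sequence
\[0\to\cF'_A\xrightarrow{\iota}\cF_A\xrightarrow{\pi}L_{1,A}\to0\]
and any $f':\cF'_A\to\cE_{2,A}$ of type $(\mu_2,\dots,\mu_d)$. By \eqref{eq:coh} for $L_1^\vee\otimes\cE_2$, we can write $f'=g\iota$. Splitting the sequence over $\bB_A$ shows that $(\pi,g)$ has type $\mu$. Over $E$, any two choices of $g$ are joined by a line segment. Thus we may move either $(\iota,\pi)$ or $f'$ along a path, keeping the other fixed, without changing the homotopy class. By induction $g_0\iota_0$ and $g_1\iota_1$ are homotopic. It remains to join the two exact sequences.

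Put $\iota_s=(1-s)\iota_0+s\iota_1$. The maximal minors of $\iota_s$ define
\[\pi'_s:\cF\to\det\cF\otimes(\det\cF')^{-1}\cong L_1 .\]
For $a=0,1$, the map $\pi'_a$ is a non-zero scalar multiple of $\pi_a$. So it suffices to find a path over which $\pi'_s$ is surjective, because the sequence is then exact.

Let $Z\subset X\times\mathbb P^1$ be the zero locus of the homogenisation of $\pi'_s$. It misses $s=0$ and $s=1$, so it is finite over $X$. On a component of $Z$ which dominates $X$, the characteristic polynomial of $1/s$ has coefficients in $H^0(\cO_X)=E$. Hence there is $P\in E[s]$, with $P(0)P(1)\ne0$, such that $Z\cap\{s\neq\infty,\ P\ne0\}$ lies over finitely many closed points $y$.

By Lemma~\ref{lem:path}, choose $A$ avoiding the roots of $P$ and the fibres $Z_y$. The cokernel of $\pi'_s$ over $\cO_{X,A}$ is killed by a power of the ideal of these points $y$. It vanishes over each $C_y\wot A$, so it is zero.
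\end{proof}

\subsection{Links}
Two matrix representations of open subgroups of $G_K$ are \emph{linked} if, on some open subgroup $G_{K'}$, they are the fibres at $0$ and $1$ of a continuous homomorphism $G_{K'}\to\GL_d(A)$. Here $A$ is a path, and all fibres are required to be semistable with the same Hodge type and determinant. Let $\sim$ be the equivalence relation generated by the links whose fibres are all crystalline. Conjugate crystalline representations are equivalent, as one sees by conjugating by $1-s+sg$.

\begin{thm}\label{thm:link}
Let $\rho:G_K\to\GL_d(E)$ be semistable, with Frobenius eigenvalues $\alpha_i$ such that $\alpha_i/\alpha_j$ is not a root of unity for $i\ne j$. Then $\rho$ is linked to a crystalline $\rho_0$ with the same $\varphi$-module, and $\rho_0$ is equivalent to a direct sum of characters.
\end{thm}

\begin{proof}
Twist so that the Hodge--Tate weights are non-negative, and let $\mu$ be given by these weights. The $\varphi$-module $\bD=D_{\rm st}(\rho)$ is a sum of rank one modules $\bD_i$. Over any finite $K'/K$, its $E$-stable submodules are the partial sums $\bD_I$.

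Let $\cE=\bigoplus L_i$ be the bundle attached to $(\bD,\varphi)$, ordered by degree. Its completion at $\infty$ is $\bB\otimes_{K_0}\bD=\bB_E^d$. A filtration over $K'$ of the given Hodge type is described by some $g\in\GL_d(K'\otimes E)$, with $\mathrm{Fil}^0(B_{\rm dR}\otimes\bD)=gt^\mu\bB_E^d$.

\emph{Step 1: good matrices.} Fix $k$ larger than all the weights. For $\gamma\in\GL_d(\bB_A/t^k)$, consider the map of Banach $A$-modules
\[T_\gamma:H^0(\cE)\wot A\to\bB_A^d/t^\mu\bB_A^d,\qquad x\mapsto\gamma^{-1}x .\]
Call $\gamma$ \emph{good} if $T_\gamma$ is surjective and its kernel is free of rank $d$. This is an open condition. Indeed, the target is orthonormalisable, so $T_\gamma$ has a continuous section $S$, and
\[T_{\gamma'}=T_\gamma\bigl(1+S(T_{\gamma'}-T_\gamma)\bigr).\]
If $\cO_{X,A}^d\to\cE_A$ has type $\mu$, with matrix $\gamma t^\mu\gamma'$, then $\gamma$ is good by \eqref{eq:coh}.

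Write $B_{\rm st}=B_{\rm cris}[u]$, with monodromy $-d/du$ and with $u$ mapping into $\bB$. The operator $\exp(uN)$ identifies $(B_{\rm cris}\otimes\bD)^{\varphi=1}$ with $(B_{\rm st}\otimes\bD)^{\varphi=1,N=0}$. So for $A=E$, the kernel of $T_{\exp(-uN)g}$ is $V_{\rm st}(\bD,N,g)$. This matrix is good exactly when the associated subbundle of $\cE$ is trivial, that is, when $(\bD,N,g)$ is admissible.

Now let $h\in A$ and $g\in\GL_d(K'\otimes A)$, and suppose that $\gamma=\exp(-uhN)g$ is good. Let $\sigma\in G_{K'}$ act on $H^0(\cE)\wot A$ by $\exp((\sigma u-u)hN)\circ\sigma$. This action is continuous and preserves $\ker T_\gamma\cong A^d$. We obtain a family of representations whose fibre at $a$ is semistable, with filtered module $(\bD,h(a)N,g(a))$. The determinant of this module does not depend on $a$.

\emph{Step 2: removing the monodromy.} By a theorem of Colmez \cite{Colmez}, $\overline K$ is dense in $\bB/t^k$. Let $g_\rho$ describe the filtration of $\rho$, and choose $u'\in\overline K$ close to $u$. Over the unit disc, take $h=s$ and $g=\exp((s-1)u'N)g_\rho$. Then
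\[\exp(-usN)\,g=\exp\bigl((s-1)(u'-u)N\bigr)\exp(-uN)\,g_\rho\]
is close to a constant good matrix, and so is good. This links $\rho$ to a crystalline $\rho_0$. From now on $N=0$.

\emph{Step 3: homotopies give equivalences.} Let $\gamma\in\GL_d(\bB_E/t^k)$ be good. Any two elements of $\GL_d(\overline K\otimes E)$ close to $\gamma$ are joined by a good line segment. So, by density, $\gamma$ determines an equivalence class $[\gamma]$ of crystalline representations. If $\gamma$ is good over a path $A$, then approximating it in $\GL_d(\overline K\otimes A)$ shows that $[\gamma(0)]=[\gamma(1)]$.

Suppose that $\beta\in\GL_d(\bB_E)$ stabilises $t^\mu\bB_E^d$. By Lemma~\ref{lem:path}, the matrix $1-s+s\beta$ is invertible over some path. It and its inverse preserve $t^\mu\bB_A^d$, by the Cayley--Hamilton theorem. Hence $[\gamma\beta]=[\gamma]$. A map $\cO_X^d\to\cE$ of type $\mu$ therefore determines an equivalence class, and homotopic maps determine the same class.

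\emph{Step 4: a split filtration.} Let $h_1\ge\dots\ge h_d$ be the averages over the embeddings of the ordered Hodge--Tate weights. Let $v_i\in\Q$ be the average weight that a filtration on $\bD_i$ must have in order to be admissible. Weak admissibility for $\rho_0$ gives
\[\sum_{i\in I}v_i\le h_1+\dots+h_{|I|},\]
with equality when $|I|=d$. So $(v_i)$ is a rational convex combination of permutations of $(h_i)$. Pass to an extension whose degree clears the denominators. Above each embedding of $K$, distribute these permutations of its weights in the given proportions. This gives an admissible filtration which is a direct sum of filtrations on the $\bD_i$.

\emph{Step 5: conclusion.} Perturb this filtration and that of $\rho_0$ so that, at every embedding, they are transverse to all the $\bD_I$. By Step 3 this does not change their classes. In both filtrations, $\bD_I$ now has the $|I|$ largest weights at each embedding. So the two filtered modules on $\bD_{\{j,\dots,d\}}$ have the same Harder--Narasimhan polygon.

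The functor from filtered $\varphi$-modules to bundles preserves Harder--Narasimhan filtrations (\cite[\S10.5]{FF}). Hence the two maps $\cO_X^d\to\cE$ satisfy the hypotheses of Proposition~\ref{prop:homotopy}. Step 3 finishes the proof.
\end{proof}

\begin{cor}\label{cor:link}
Suppose that $p\nmid d$, and let $\fC$ be a component of $\Spec R^{\tau,\lambda,\psi}$. Then there are a finite extension $K_1/K$ and de Rham characters $\chi_1,\dots,\chi_d$ of $G_{K_1}$ with the following property.

Let $\rho_1$ be a lift of $\rhobar|_{G_{K_1}}$ with determinant $\psi$ which is a sum of de Rham characters with the same labelled weights as the $\chi_i$. For every large enough $K'/K_1$, the semistable lifting ring over $K'$ has a component $\fC'$ containing the image of $\fC$, and a crystalline component $\fC''$ containing $\rho_1$. They meet at a crystalline point with distinct Frobenius eigenvalues.
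\end{cor}

\begin{proof}
After extending $K$, and replacing $\fC$ by a component containing its image, we may assume that $\tau$ is trivial. By \ref{ss:rings}(a), the unramified twists of the indecomposable summands of the Weil--Deligne representation vary freely on $\fC$, subject to the determinant. By Baire's theorem, we can choose a point $\rho$ of $\fC$ at which no two Frobenius eigenvalues from different summands have ratio in $q_K^\Z\cdot\mu_\infty$. Every restriction of $\rho$ is then a regular point.

Theorem~\ref{thm:link} gives $\rho_0$ and the $\chi_i$. On a small enough subgroup, the summands of $\rho_1$ differ from the $\chi_i$ by unramified characters which are trivial modulo $\varpi$ and have product one. Interpolating $d-1$ of their Frobenius values linearly gives $\rho_1\sim\bigoplus\chi_i\sim\rho_0$.

For large $K'$, the finitely many links involved take values in $1+\varpi M_d(A^\circ)$. So they define maps from the irreducible schemes $\Spec A$ to the semistable lifting space. By \ref{ss:rings}(c), $\rho_0$ and $\rho_1$ lie on one crystalline component $\fC''$. The unique component $\fC'$ through $\rho|_{G_{K'}}$ contains both $\rho_0$ and the image of $\fC$.
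\end{proof}

\section{Patching in prime dimension}\label{sec:patch}

\subsection{The global data}\label{ss:data}
Let $d\ne p$ be an odd prime. Let $F/F^+$ be a CM extension which is unramified at all finite places and split above $p$. We identify each split place of $F^+$ with a chosen place of $F$ above it. Let $M^+/F^+$ be a totally real cyclic extension of degree $d$, split above $p$, and put $M=FM^+$.

Let $\theta:G_M\to\cO^\times$ be a de Rham character with $\theta\theta^c=\varepsilon^{d-1}$. Put $r_0=\Ind_{G_M}^{G_F}\theta$, with reduction $\rbar$ and determinant $\psi$. We assume the following.
\begin{itemize}
\item The labelled Hodge--Tate weights of $r_0$ are distinct.
\item The set $S'$ of places $v\nmid p$ at which $r_0$ ramifies consists of places split in $F$, and $r_0(I_v)$ has order prime to $p$ for $v\in S'$.
\item There is a non-empty subset $S_a\subset S'$ such that for $v\in S_a$, we have $q_v\equiv1\bmod p$, the place $v$ is inert in $M^+$, and $\rbar|_{I_v}$ is a sum of $d$ distinct tame characters.
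\end{itemize}

A \emph{lift} of $\rbar$ will mean a lifting $r$ with $\det r=\psi$ and $r^c\cong r^\vee\varepsilon^{d-1}$, such that $r(I_v)\to\rbar(I_v)$ is injective for all $v\nmid p$. Let $R$ be the corresponding universal deformation ring. Let $R_p$ be the completed tensor product of the local lifting rings with determinant $\psi$ at the places $v\mid p$ of $F^+$. A choice of universal lift gives a map $R_p\to R$.

A \emph{component} $\fC\subset\Spec R_p$ is a product of geometrically irreducible components of rings $R_v^{\tau_v,\lambda_v,\psi}$. Let $R_\fC$ be the corresponding quotient of $R$.

To a regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $\GL_d(\A_F)$ is attached a Galois representation $r$ with
\[\WD(r|_{G_{F_v}})^{F\text{-ss}}=\rec\bigl(\Pi_v|\det|^{(d-1)/2}\bigr)\]
at all finite places (\cite{Car}). Such $r$ are called \emph{automorphic}. A component is automorphic if it contains an automorphic lift. By \cite{AC}, $r_0$ is automorphic. Automorphy is also insensitive to a soluble CM base change over which $r$ stays irreducible (see \cite[Lemma 4.2.2]{BLGGT}).

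\begin{lem}\label{lem:char}
Let $a_\kappa$ be integers indexed by the embeddings $\kappa:M\to\Qpbar$, with $a_{\kappa c}=-a_\kappa$. There is a residually trivial de Rham character $\eta$ of $G_M$ with these weights which is unramified outside $p$ and satisfies $\eta\eta^c=1$.
\end{lem}

\begin{proof}
Let $T$ be the norm one torus of $M/M^+$. The quotient of $\prod_vT(\cO_v)$ by the roots of unity of $M$ is open in the compact group $T(M^+)\backslash T(\A^\infty)$. The $a_\kappa$ define an algebraic character of the factors above $p$. Multiply it by a finite order character of these factors so that it kills the roots of unity. Now extend it, divide by its Teichm\"uller part, and compose with $z\mapsto z/z^c$.
\end{proof}

\subsection{Galois cohomology}\label{ss:coh}
We give the calculations, since $p=2$ is allowed. Let $\mathcal G=\GL_d\rtimes\{1,j\}$, where $j$ acts by inverse transpose. For a lift $r$, the pairing between $r$ and $r^c$ is symmetric because $d$ is odd. Since $p\nmid d$, there is a unique multiple of it which has the same reduction and determinant as a fixed pairing for $r_0$. So $r\varepsilon^{(1-d)/2}$ extends canonically to a homomorphism $G_{F^+}\to\mathcal G$ whose composite with $\mathcal G\to\mathcal G/\SL_d$ is fixed. The deformation problem is thus governed by the self-dual $G_{F^+}$-module $\ad^0=\mathfrak{sl}_d$. Neither $\ad^0$ nor $\ad^0(1)$ has invariants, even at a place of $S_a$.

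Let $S$ consist of $S'$ and the places above $p$ and $\infty$. At $v\in S'$, the local lifting ring is formally smooth of relative dimension $d^2-1$, because it classifies representations of a group of $p$-cohomological dimension one. At $v\mid\infty$ it classifies symmetric matrices of fixed determinant, so it is formally smooth of relative dimension $d(d+1)/2-1$. The completed tensor product $R^{\rm loc}$ over $S$ is therefore a power series ring over $R_p$. The preimage in it of any component has relative dimension
\[b=(d^2-1)|S|.\]
The $S$-framed deformation ring, with framings in $\SL_d$, is $R[[z_1,\dots,z_b]]$.

Put $h=\dim H^1(G_{F^+,S},\ad^0(1))$. The framed ring is a quotient of a power series ring over $R^{\rm loc}$. By the usual obstruction theory (as in \cite[\S4]{KW}), the number of variables is the dimension of $H^1$, and the number of relations is at most the dimension of $H^2$, of the mapping fibre of
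\[C^\bullet(G_{F^+,S},\ad^0)\to\bigoplus_{v\in S}C^\bullet(G_{F^+_v},\ad^0).\]
Both dimensions equal $h$, the first by the Greenberg--Wiles formula and the second by the Poitou--Tate sequence. These hold for $p=2$, as $S$ contains the infinite places. Hence
\begin{equation}\label{eq:KW}
\dim R_\fC\ge1\quad\text{for every component }\fC.
\end{equation}

A \emph{Taylor--Wiles place} of level $m$ is a place $v\notin S$, split in $F(\zeta_{p^m})$, at which $\rbar(\mathrm{Frob}_v)$ has distinct eigenvalues. We choose one eigenvalue $\alpha_v$, with eigenprojection $e_v$. Every local lifting at $v$ is a sum of characters. We allow those on which inertia acts by $\diag(\delta_v,\dots,\delta_v,\delta_v^{1-d})$ for some character $\delta_v$, the last line lifting the $\alpha_v$-eigenspace. The tangent space of this condition exceeds the unramified one by one dimension. Its annihilator consists of the unramified classes $\xi$ with $\tr(e_v\xi(\mathrm{Frob}_v))=0$.

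We claim that each non-zero $\xi\in H^1(G_{F^+,S},\ad^0(1))$ fails this condition at infinitely many such places. The group $H=\rbar(G_{F(\zeta_{p^m})})$ has order prime to $p$. A place of $S_a$ provides it with a diagonal element with distinct entries, and with an element permuting the axes cyclically. Its non-diagonal elements have distinct eigenvalues. So the eigenprojections of its regular semisimple elements span $M_d(\F)$, and $(\ad^0)^H=0$.

Let $L$ be the extension of $F(\zeta_{p^m})$ cut out by $\rbar$. By inflation and restriction, $\xi|_{G_L}\ne0$. So there are $g\in G_{F(\zeta_{p^m})}$, with $\rbar(g)$ regular semisimple, and an eigenprojection $e$ of $\rbar(g)$ such that $\tr(e\,\xi(G_L))\ne0$. After multiplying $g$ by an element of $G_L$, we have $\tr(e\,\xi(g))\ne0$. The claim follows from Chebotarev's theorem.

For each $m$, we can therefore choose a set $Q=Q_m$ of $h$ such places which kills the dual Selmer group. By the Greenberg--Wiles formula, the corresponding framed ring $R_Q[[z]]$ is a quotient of
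\[R_\infty=R^{\rm loc}[[x_1,\dots,x_h]].\]
Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{v\in Q}k_v^\times$. The characters $\delta_v$ make $R_Q[[z]]$ an algebra over $\cO[\Delta_Q][[z]]$. This ring is a quotient of $S_\infty=\cO[[y_1,\dots,y_h,z_1,\dots,z_b]]$, whose augmentation ideal we denote by $\fa$. The preimage $\fC_\infty\subset\Spec R_\infty$ of any component has dimension $\dim S_\infty$.

\subsection{Automorphic forms}\label{ss:forms}
Let $\G$ be the unitary group over $\cO_{F^+}$ of the Hermitian form $\sum_{i=1}^dx_ix_i^c$, with centre $Z$. It is compact at infinity and reductive at every finite place. We use \cite[Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9]{Lab}, restricting to representations which are unramified at the inert places and have irreducible Galois representation. For these, base change is a bijection from automorphic representations of $\G$ to the $\Pi$ above. It preserves the components at split places, and the multiplicities are one. Let $\omega$ be the $p$-adic character of $Z(F^+)\backslash Z(\A^\infty)$ given by the central character attached to $r_0$.

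We fix the level $U$ and the coefficients away from $p$ as follows.
\begin{itemize}
\item For $v\notin S$, take $U_v=\G(\cO_v)$.
\item For $v\in S'\setminus S_a$, take $U_v=\GL_d(\cO_v)$, with coefficients in a lattice in $\sigma_\ft^\vee$, where $\ft=(r_0|_{I_v},0)$.
\item For $v\in S_a$, take the subgroup of matrices which are upper unipotent modulo $v$. The coefficients are a non-trivial additive character of $k_v$, evaluated on the sum of the superdiagonal entries.
\end{itemize}
For $v\in S_a$ we have $H^1(G_{F_v},\ad^0)=0$. So only one local component can occur at $v$. It is supercuspidal of depth zero, and it contains the generic character once.

Let $W$ be a finite $\cO$-module with a continuous action of $U_p$, in which the centre acts by $\omega^{-1}$. Let $\cS(U,W)$ be the module of functions on $\G(F^+)\backslash\G(\A^\infty)$, with values in $W$ tensored with the fixed coefficients, such that $f(guz)=\omega(z)u^{-1}f(g)$. The finite groups
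\[\Gamma_g=\bigl(UZ(\A^\infty)\cap g^{-1}\G(F^+)g\bigr)/Z(F^+)\]
embed in the image of $U_v$ in $\mathrm{PGL}_d(F_v)$ for $v\in S_a$. So they have order prime to $p$, and $\cS(U,\cdot)$ is exact.

Call $W$ \emph{classical} if it is a lattice in some $(\sigma\otimes W_\lambda)^\vee$ with $\sigma$ smooth. If $\fm$ is the Hecke ideal of $\rbar$, we then have
\begin{equation}\label{eq:forms}
\cS(U,W)_\fm\otimes\Qpbar=\bigoplus_r\Hom_{U_p}(\sigma,\Pi_p(r)).
\end{equation}
The sum is over the automorphic lifts of Hodge type $\lambda$, and $\Pi_p(r)$ is the product of the corresponding generic representations at the chosen places above $p$.

For $v\in Q$, let $U_0(v)$ consist of the matrices whose last row is $(0,\dots,0,*)$ modulo $v$. Let $U_1(v)$ be the kernel of the character $\det(g)g_{dd}^{-d}$, with values in the maximal $p$-quotient of $k_v^\times$. Let $V_v$ be the Hecke operator of $\diag(1,\dots,1,\varpi_v)$. Let $\cS_Q(W)$ be the localisation of $\cS(U_1(Q),W)$ at $\fm$ and the $V_v-\alpha_v$.

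Suppose that $W$ is classical. Then $\cS_Q(W)$ is free over $\cO[\Delta_Q]$, as the $\Gamma_g$ have order prime to $p$. The local components at $v\in Q$ are irreducible principal series whose characters are residually distinct. Their Jacquet modules show that the Galois representations satisfy the condition of \ref{ss:coh}, with $\delta_v$ given by the action of $\Delta_Q$. So $R_Q$, which is generated by traces, acts on $\cS_Q(W)$ through Hecke operators.

The $\Delta_Q$-coinvariants of $\cS_Q(W)$ are the corresponding module at level $U_0(Q)$. The projection from $\cS(U,W)_\fm$ to this module is an isomorphism. Indeed, the ranks agree. By Macdonald's formula, the composite with the trace back to level $U$ acts on each eigenspace by a product of factors $(q_v\beta-\beta')/(\beta-\beta')$, where $\beta\ne\beta'$ are Satake parameters. These factors are units.

We now patch the modules $\cS_{Q_m}(W)[[z]]$ along a fixed non-principal ultrafilter, as in \cite[\S9]{Scholze}. This gives maps $S_\infty\to R_\infty$ and $R_\infty/\fa\twoheadrightarrow R$, and finite $R_\infty$-modules $M_\infty(W)$ which are finite free over $S_\infty$. They satisfy
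\[M_\infty(W)/\fa=\cS(U,W)_\fm,\]
compatibly with the Hecke operators at $p$. The action of $R_p$ factors through a finite union of potentially semistable quotients of Hodge type $\lambda$. By the dimension count, $M_\infty(W)$ is maximal Cohen--Macaulay over the resulting quotient of $R_\infty$. In particular its support is a union of sets $\fC_\infty$.

\begin{lem}\label{lem:support}
Let $\fC$ be a component of Hodge type $\lambda$, and let $W\subset(\sigma\otimes W_\lambda)^\vee$ be classical.
\begin{enumerate}
\item If $\fC_\infty$ lies in the support of $M_\infty(W)$, then $\fC$ is automorphic.
\item If $r$ is an automorphic lift on $\fC$, then $M_\infty(W)$ is locally free at $r$, with fibre $\Hom_{U_p}(\sigma,\Pi_p(r))$.
\item If $\fC$ is automorphic, then $R_\fC$ is finite over $\cO$ and all its $\Qpbar$-points are automorphic.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the map $\fC_\infty\to\Spec S_\infty$ is finite, hence surjective. Its fibre over $\fa$ has a point of characteristic zero, and every such point lies in the support of \eqref{eq:forms}. In (2), $r$ is a regular point by \ref{ss:rings}(b), so the Cohen--Macaulay module is free there. For (3), use (2) to find a $W$ whose support contains $\fC_\infty$. Then $\Spec R_\fC$ is closed in the fibre considered in (1).
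\end{proof}

\begin{prop}\label{prop:raise}
Suppose that $S'=S_a$. Let $\fC'$ be a semistable component and $\fC''$ a crystalline component. Suppose that they meet at a point $x$ of characteristic zero whose Frobenius eigenvalues are distinct at each place above $p$. If $\fC''$ is automorphic, then so is $\fC'$.
\end{prop}

\begin{proof}
Let $U_p$ be a product of Iwahori subgroups, let $W$ be a lattice in $W_\lambda^\vee$, and put $\mathcal M=M_\infty(W)[1/p]$. For each $v\mid p$, the Iwahori--Hecke algebra acts on $\mathcal M$, with Bernstein generators $T_i$ and $X_i$. Normalise the $X_i$ so that $\prod(T-X_i)$ is the characteristic polynomial of Frobenius. This identity holds at each finite level with a fixed denominator, so it holds on $\mathcal M$.

\emph{Duality.} At split places, the automorphism $g\mapsto g^c$ of $\G$ is the inverse transpose. Let $\nu\in\G(\A^\infty)$ be the antidiagonal permutation matrix $w_0$ above $p$ and at $S_a$. Let it be $\diag(1,\dots,1,\varpi_v^{-1})$ at $v\in Q$, and $1$ elsewhere. Then $\vartheta(g)=\nu^{-1}g^c\nu$ preserves the level, and carries the rational coefficient representation to its dual. If $W'\subset W_\lambda^\vee$ is the dual lattice, we get a perfect pairing
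\[\langle f,f'\rangle=\sum_g|\Gamma_g|^{-1}\bigl(f(g),f'(g^c\nu)\bigr).\]
The adjoint of the Hecke operator of $g$ is that of $\vartheta(g)^{-1}$. So the spherical operators, the $V_v$ and the elements of $\Delta_Q$ are self-adjoint. Thus $\sum_{a\in\Delta_Q}\langle af,f'\rangle a^{-1}$ is a perfect $\cO[\Delta_Q]$-bilinear pairing between $\cS_Q(W)$ and $\cS_Q(W')$, for which $R_Q$ is self-adjoint. Patching gives an $R_\infty$-linear isomorphism
\begin{equation}\label{eq:dual}
\mathcal M\cong\Hom_{S_\infty}(\mathcal M,S_\infty[1/p]).
\end{equation}
At $p$, adjunction sends $T_i$ to $T_{d-i}$, and $T_t$ to $T_{w_0tw_0}$ for dominant $t$. By additivity of lengths, on these generators it agrees with conjugation by $T_{w_0}^{\pm1}$. After modifying \eqref{eq:dual} by this invertible operator, all the $T_i$ and $X_i$ are self-adjoint.

\emph{The branches at $x$.} Let $I$ be the set of pairs of Frobenius eigenvalues of $x$, at the same place $v$, with ratio $q_v$. These pairs are the edges of a disjoint union of chains. By \ref{ss:rings}(a), the completion at $x$ of the semistable quotient of $R_\infty[1/p]$ is a power series ring over
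\[E[[a_j,b_j:j\in I]]/(a_jb_j).\]
Here $a_j$ is the ratio of the eigenvalues minus $q_v$, and $b_j$ is the corresponding entry of $N$. For $I'\subset I$ there is a branch $Y_{I'}$, on which $a_j=0$ for $j\in I'$ and $b_j=0$ for $j\notin I'$. Its generic Jordan blocks are the connected pieces of the graph with edge set $I'$; we call these pieces segments.

The branch $Y_\varnothing$ lies in the support of the completion $\widehat{\mathcal M}$. By Lemma~\ref{lem:support}(1), it suffices to show that every branch does. If not, there are $I'$ and $j\notin I'$ such that $Y_{I'}$ lies in the support and $Y_{I'\cup\{j\}}$ does not.

We have $\widehat{\mathcal M}=\bigoplus_w\widehat{\mathcal M}_w$, where $w$ runs over the orderings of the eigenvalues at each place, and $X_i$ acts on $\widehat{\mathcal M}_w$ by the $i$th eigenvalue. The intertwiner $\varphi_i=T_iX_i-X_iT_i$ is skew-adjoint. It maps $\widehat{\mathcal M}_w$ to $\widehat{\mathcal M}_{s_iw}$, and
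\[\varphi_i^2=\pm(X_i-q_vX_{i+1})(X_{i+1}-q_vX_i).\]
So the generic rank of $\widehat{\mathcal M}_w$ on $Y_{I'}$ depends only on the orderings which $w$ induces on the segments. The number of $w$ inducing given orderings is
\[\prod_{v\mid p}d!\Big/\prod_{\text{segments}}(\text{length})!\,.\]
By Lemma~\ref{lem:support}(2) and \ref{ss:rings}(b), this is also the total generic rank, since it is the dimension of the Iwahori invariants of a generic representation of this type. So for one choice of orderings of the segments, all the corresponding $\widehat{\mathcal M}_w$ have rank one. The edge $j$ joins two different segments. We can therefore choose such a $w$ in which its ends occupy adjacent positions $i$ and $i+1$.

\emph{Parity.} Localise at the generic point of $Y_{I'}\cap\{a_j=0\}$. Only one branch of the support passes through this point. So $\widehat{\mathcal M}$ becomes a free module over a discrete valuation ring $\mathcal V$ with uniformiser $a_j$.

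Let $\mathbb T$ be the image of $R_\infty[1/p]$ in $\operatorname{End}\mathcal M$. Then \eqref{eq:dual} reads $\mathcal M\cong\Hom_{\mathbb T}(\mathcal M,\Omega)$, with $\Omega=\Hom_{S_\infty}(\mathbb T,S_\infty[1/p])$. This isomorphism forces $\Omega$ to become free of rank one over $\mathcal V$. We obtain a perfect $\mathcal V$-valued pairing, for which the summands $\widehat{\mathcal M}_w$ are orthogonal.

Let $e$ and $e'$ generate the summands for $w$ and $s_iw$, and write $\varphi_ie=ce'$. Then
\[c^2(e',e')=-(e,\varphi_i^2e)=(\text{unit})\cdot a_j\,(e,e).\]
Since $(e,e)$ and $(e',e')$ are units, the left side has even valuation and the right side has valuation one. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:full}
Every component $\fC$ is automorphic.
\end{thm}

\begin{proof}
We use soluble totally real extensions of $F^+$ which are split at $S_a$ and have prescribed completions at finitely many other places (\cite[Lemma 4.1.2]{CHT}). They preserve the hypotheses of \ref{ss:data}.

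First choose an extension $F_1$ whose completions above $p$ contain the fields $K_1$ of Corollary~\ref{cor:link}. We transport the local data to all the places above $p$ by conjugation. By Lemma~\ref{lem:char}, we can twist $\theta|_{G_{MF_1}}$ to a congruent character $\theta_1$ whose $d$ local constituents at each place have the weights of the $\chi_i$. The ratio $\det(\Ind\theta_1)/\psi$ has finite $p$-power order. Twisting by its $(-1/d)$th power, we may assume that it is trivial. Then $\Ind\theta_1$ is an automorphic lift of $\rbar|_{G_{F_1}}$.

Now pass to an extension $F'/F_1$ which kills the ramification at $S'\setminus S_a$ and is large enough above $p$ for Corollary~\ref{cor:link}. Over $F'$, we obtain an automorphic component $\fC''$ and a component $\fC'$ containing the image of $\fC$. By Proposition~\ref{prop:raise}, $\fC'$ is automorphic.

The ring $R$ is finite over the deformation ring $R'$ for $F'$. Indeed, modulo the maximal ideal of $R'$ the universal representation has finite image, and its traces generate $R$. Components are stable under conjugation by matrices congruent to $1$, so $\Spec R_\fC$ maps into $\Spec R'_{\fC'}$ as a set. Lemma~\ref{lem:support}(3) now shows that $R_\fC$ is finite over $\cO$. By \eqref{eq:KW}, it has a $\Qpbar$-point. This point is automorphic over $F'$, and hence over $F$.
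\end{proof}

\section{Ordinary parts}\label{sec:ord}

We return to dimension $n$. Let $\rhobar:G_K\to\GL_n(\F)$ be a direct sum of characters. Let $V_i=\sigma_i\otimes W_{\lambda_i}$ be finitely many representations of $\bK$, with $\sigma_i$ smooth and irreducible. Let $B$ be the image of $\cO[\bK]$ in $\prod_i\operatorname{End}(V_i^\vee)$, a finite flat $\cO$-algebra. Let $\Sigma$ be the set of pairs $(\tau,\lambda_i)$ such that $m(\sigma_i,\ft)\ne0$ for some $\ft$ of inertial type $\tau$.

\begin{prop}\label{prop:module}
There are a power series ring $R'$ over $R^\Sigma$ and a finite $R'$-module $\cP$ with a commuting right action of $B$, such that:
\begin{enumerate}
\item $\cP$ is flat over $B$;
\item on each component of type $\ft$ and Hodge type $\lambda$, the generic rank of $\cP\otimes_BV_i^\vee$ is $m(\chi_{V_i};\ft,\lambda)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an odd prime $d>n$ different from $p$.

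\emph{The fields.} Choose a cyclic extension $M_0/\Q$ of degree $d$ and prime conductor $\ell_0$ in which $p$ splits. Choose a totally real field, unramified at $\ell_0$, with a completion isomorphic to $K$. Let $F$ be obtained from it by adjoining the square roots of two coprime negative fundamental discriminants which are squares in $\Q_p$ and $\Q_{\ell_0}$. Then $F/F^+$ is unramified at all finite places and split above $p\ell_0$, and there is a place $v_0$ with $F^+_{v_0}\cong K$.

Put $M^+=F^+M_0$. Let $S_a$ be the set of places above a prime $\ell$ which splits completely in $F(\zeta_p)$ and is inert in $M_0$.

\emph{The local residual representations.} At $v_0$, put $n_v=n$ and $\rhobar_v=\rhobar$. At the other places $v\mid p$, put $n_v=1$ and let $\rhobar_v$ be trivial. At these other places we read every $V_i$ as the trivial representation.

Write $e=e_v=d-n_v$. Fix integers $\nu_2>\dots>\nu_e$, larger than all entries of the $\lambda_i$. Let $\chibar_1$ be unramified, and for $2\le j\le e$ let $\chibar_j$ be an unramified twist of $\overline\varepsilon^{\nu_j+d-j}$. Put
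\[\rhobar'_v=\chibar_1\oplus\dots\oplus\chibar_e\oplus\rhobar_v .\]
Choose the twists so that, at a uniformiser $\varpi_v$, the ratio of each $\chibar_j$ to any other constituent of $\rhobar'_v$ takes a value outside $\F_p$. In particular these ratios are different from $1$ and $\overline\varepsilon^{\pm1}$.

\emph{The character $\theta$.} Given characters $M_w^\times\to\overline\F_p^\times$ for all $w\mid p\ell$, there is a global character $\overline\beta$ with these components which ramifies elsewhere only at primes of absolute degree one. Indeed, by Chevalley's congruence subgroup theorem, the product of the given characters kills those $p\ell$-units which are $1$ modulo a suitable finite set of such primes. (By Grunwald--Wang, a $2a$th power at almost all primes of degree one is an $a$th power.) The product therefore extends to the id\`ele class group.

Let $\theta$ be the Teichm\"uller lift of $\overline\beta/\overline\beta^c$, multiplied by $\varepsilon^{(d-1)/2}$ and by a character from Lemma~\ref{lem:char}. We choose $\overline\beta$ so that $\rbar|_{G_{F_v}}\cong\rhobar'_v$ for $v\mid p$. Above $\ell$, we give $\overline\theta$ order $(\ell^d-1)/(\ell-1)$ on inertia; this number is prime to $p$. We take the weights to be distinct, with large sum at each embedding of each chosen $F_v$. The hypotheses of \ref{ss:data} are then satisfied.

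\emph{The ring $R'$.} Let $P_v=L_vN_v$ be the upper parabolic subgroup with Levi factor $L_v=\GL_1^e\times\GL_{n_v}$, and put $u=\dim N_v$. Let $R_v^\flat$ classify the liftings of $\rhobar'_v$ with determinant $\psi$ which preserve a lifting of the flag of $P_v$, and whose $j$th character is $\varepsilon^{\nu_j+d-j}$ on inertia for $2\le j\le e$.

By the choice of the $\chibar_j$, the flag is unique and the relevant groups $H^2$ vanish. The first character is determined by $\psi$. So $R_v^\flat$ is a quotient of the lifting ring of $\rhobar'_v$. It is also a power series ring over $R^\square_{\rhobar_v}$, in
\[u+(1+[F_v:\Q_p])u+e-1\]
variables, which come from the flag, the cocycles and the unramified twists.

Let $R'$ be the quotient of $R_\infty$ on which these conditions hold, and on which the last block is classified by $R^\Sigma$ at $v_0$ and is unramified at the other places. It is a power series ring over $R^\Sigma$.

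If the last block has Hodge type $\lambda_i$, then the whole representation has Hodge type $\lambda'_i=(\nu_1,\nu_2,\dots,\nu_e,\lambda_i)$. Here $\nu_1=(\nu_{1,\kappa})$ is determined by $\psi$ and $\lambda_i$. It exceeds the other entries because the weights of $\psi$ are large. The representation is de Rham, because its weights strictly decrease along the flag. The count of variables shows that $R'$ is equidimensional of dimension $\dim S_\infty$. So each component of $\Spec R'$ is some $\fC_\infty$, and by Theorem~\ref{thm:full} it contains an automorphic lift.

\emph{Hida theory.} Let $W$ be a finite $B$-module. Extend it to a representation $W^\sharp$ of $\prod_vL_v(\cO_v)$ as follows. The last block acts through $B$ at $v_0$, and trivially elsewhere. For $2\le j\le e$, the $j$th factor acts by $N_{F_v/\Q_p}^{-\nu_j}$. The centre of $\GL_d$ acts by $\omega^{-1}$.

Let $J_c$ be the group of integral matrices lying in $P_v$ modulo $\varpi_v^c$ for all $v\mid p$. If $W$ is torsion and $c$ is large, then $J_c$ acts on $W^\sharp$ through its diagonal blocks. For $j\le e$, let $t_{v,j}$ be the diagonal matrix with $j$ entries $\varpi_v$ followed by ones. Letting $t_{v,j}$ act trivially on the coefficients, we get commuting Hecke operators $U_{v,j}$ at level $J_c$. Let $\cS^{\rm ord}_Q(W)$ be the localisation of $\cS_Q(W^\sharp)$ at the eigenvalues
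\begin{equation}\label{eq:Ueig}
U_{v,j}=\prod_{k\le j}(\chibar_k\overline\varepsilon^{\,k-d})(\varpi_v).
\end{equation}
The product $\mathbf U$ of all the $U_{v,j}$ carries level $J_{c+1}$ into level $J_c$. So this module does not depend on $c$, and it is exact in $W$.

Put $\cP_Q=\varprojlim_a\cS_Q^{\rm ord}(B/\varpi^a)$. This is a finite projective right $B[\Delta_Q]$-module, because the $\Gamma_g$ have order prime to $p$. By exactness, $\cS^{\rm ord}_Q(W)=\cP_Q\otimes_BW$.

Let $\sigma_i'=\xi\boxtimes1\boxtimes\dots\boxtimes1\boxtimes\sigma_i$, where the finite order character $\xi$ is chosen so that $\sigma'_i\otimes W_{\lambda'_i}$ has central character $\omega$. Inflate $\sigma'_i$ to $J_c$. Let $W'_i\subset(\sigma'_i\otimes W_{\lambda'_i})^\vee$ be the tensor product of a lattice in $\sigma_i'^\vee$ and a Weyl lattice. Let $t=t_{v,j}$ act on it by $\lambda'_i(t)t$ on the algebraic factor and trivially on the other.

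The lowest graded quotient of $W'_i$ is $W_i^\sharp$, for a lattice $W_i\subset V_i^\vee$. Modulo $\varpi^a$, the map $W'_i\to W_i^\sharp$ is $J_c$-equivariant for large $c$, and $\prod t_{v,j}$ is nilpotent on its kernel. Changing the level with $\mathbf U$ as before, we conclude that
\begin{equation}\label{eq:control}
\cP_Q\otimes_BW_i\ \text{ is the localisation of }\cS_Q(W'_i)\text{ at \eqref{eq:Ueig}.}
\end{equation}

\emph{The classical points.} Let $\Pi_v$ be a local component contributing to $\cS_Q(W_i')$, with Galois representation $r_v$. By Casselman's canonical lifting, the part of $\Hom_{J_c}(\sigma'_i,\Pi_v)$ on which the $U_{v,j}$ are invertible is $\Hom_{L_v(\cO_v)}(\sigma'_i,(\Pi_v)_{N_v})$. By the geometric lemma, each constituent of this Jacquet module selects $e$ characters of $\WD(r_v)^{\rm ss}$. If their values at $\varpi_v$ are $\alpha_1,\dots,\alpha_e$, then $U_{v,j}$ acts on that constituent by
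\[\prod_{k\le j}\Bigl(\alpha_k\,q_v^{d-k}\prod_\kappa\kappa(\varpi_v)^{\lambda'_{i,\kappa,k}}\Bigr).\]

By weak admissibility, these eigenvalues are all units exactly when the $\alpha_k$ have the $e$ smallest slopes, in order, and the Newton and Hodge polygons meet at $1,\dots,e$. Equivalently, they come from a flag in $r_v$ whose characters $\psi_1,\dots,\psi_e$ have the $e$ largest weights in decreasing order. The eigenvalue is then $\prod_{k\le j}(\psi_k\varepsilon^{k-d})(\varpi_v)$.

At each step of this flag, the weights differ by at least two. So the slopes differ by more than the valuation of $q_v$. Hence $\Pi_v$ is irreducibly induced from $e$ characters and a generic representation with the type $\ft$ of the last block. The corresponding constituent of the Jacquet module occurs once.

It follows that the localisation of $\Hom_{J_c}(\sigma'_i,\Pi_v)$ at \eqref{eq:Ueig} has dimension $m(\sigma_i,\ft)$ if $r_v$ is a point of $R_v^\flat$ whose last block has type $\ft$ and Hodge type $\lambda_i$. Otherwise it is zero.

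\emph{Patching.} The left module $B[1/p]$ is a direct sum of copies of the $V_i^\vee$. By \eqref{eq:control}, the $\cP_{Q_m}$ have bounded rank over $\cO[\Delta_{Q_m}]$, and they are lattices in sums of classical eigenspaces. We patch them to a finite projective $B\otimes_\cO S_\infty$-module $\cP$. It is flat over $B$, and by the last computation $R_\infty$ acts on it through $R'$.

Moreover $\cP\otimes_BW_i$ is the direct summand of $M_\infty(W'_i)$ cut out by \eqref{eq:Ueig}. By Lemma~\ref{lem:support}(2), its rank on a component of Hodge type $\lambda'_i$ can be computed at an automorphic lift. This gives (2).
\end{proof}

\section{The $p$-adic Breuil--M\'ezard formula}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $K/\Q_p$ be finite, and let $J$ be a compact open subgroup of an inner form of $\GL_n(K)$. Let $\rhobar:G_K\to\GL_n(\F)$ be continuous, and let $\Phi\in\cC(J)$.
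\begin{enumerate}
\item For every normalisation $\Lambda\to R^\square$ and every $f\in R^\square$,
\[|\Tr_\Phi(f)|\le\|\Phi\|_\orb\le\|\Phi\|.\]
\item The cycle $\cyc(\Phi)$, and hence $\Tr_\Phi(1)$, depends only on the restriction of $\Phi$ to the $p$-regular elements. If $J=\bK$ and this restriction is the Brauer character of a representation, then $\cyc(\Phi)$ is an effective integral cycle.
\end{enumerate}
\end{thm}

\begin{proof}
By Theorem~\ref{thm:JL} we may assume that $J=\bK$. For (1), after scaling, it suffices to show that $\Tr_\Phi$ has values in $\Lambda$ when $\|\Phi\|\le1$. Write $\Phi=\sum a_i\chi_{V_i}$, and define $B$ and $\Sigma$ as in Section~\ref{sec:ord}. Choose lattices $W_i\subset V_i^\vee$.

By Lemma~\ref{lem:Lambda}, part (1) follows if the marked rings of $\rhobar$ are integral. Part (2) is a statement about their degrees. By Lemma~\ref{lem:descent} and Proposition~\ref{prop:stack}, we may assume that $\rhobar$ is a sum of characters. By Lemma~\ref{lem:descent} again, we may replace $R^\Sigma$ by the ring $R'$ of Proposition~\ref{prop:module}.

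Let $\cA$ be a separable extension of the completed local ring of $R'$ at a minimal prime of $R'/\varpi$. Let $C\subset\cA$ be a coefficient ring. Put $\cP'=\cP\otimes_{R'}\cA$ and $B_C=B\otimes_\cO C$. The module $\cP'$ is finite over $C$. It is flat over $B$, because $\cA$ is flat over $R'$. The radical of $B_C$ is generated by the radical $\mathfrak r$ of $B$, and
\[\operatorname{Tor}_1^{B_C}(\cP',B_C/\mathfrak rB_C)=\operatorname{Tor}_1^B(\cP',B/\mathfrak r)=0 .\]
So $\cP'$ is a finite projective $B_C$-module.

Let $f\in\cA$. Write $\cP'$ as a direct summand of a finite free $B_C$-module, and extend $f$ by zero. Let $b_f\in B_C$ be the sum of the diagonal entries of the resulting matrix. By Proposition~\ref{prop:module}(2),
\[\Tr_{\cA/C}(z_\Phi f)=\sum_ia_i\tr_C(f\mid\cP'\otimes_BW_i)=\sum_ia_i\tr_C(b_f\mid C\otimes_\cO W_i).\]
The element $b_f$ is a finite $C$-linear combination of elements $g\in\bK$. For each such $g$ we have $\sum_ia_i\tr(g\mid W_i)=\Phi(g^{-1})$. So if $\|\Phi\|\le1$, the trace lies in $C$. This proves (1).

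For (2), write the restriction of $\Phi$ to the $p$-regular elements as $\sum_Vb_V\chi_V$. Here $V$ runs over the irreducible constituents of the reductions of the $V_i$, and $\chi_V$ is the Brauer character. Taking $f=1$ and using flatness, we find that the degree of $(\cA,z_\Phi)$ is
\[\sum_Vb_V\dim_{C/\varpi}(\cP'\otimes_BV^\vee).\]
It vanishes if all the $b_V$ do, and it is a non-negative integer if all the $b_V$ are.
\end{proof}

\begin{cor}\label{cor:quat}
Let $D$ be the non-split quaternion algebra over $K$, let $\rhobar$ be two-dimensional, and fix a normalisation. For each $f\in R^\square$ there is a unique bounded linear map $\iota_{D,f}$, from the continuous class functions $\cO_D^\times\to\mathbb C_p$ to $\Lambda\wot\mathbb C_p$, such that
\[\iota_{D,f}(\chi_{\sigma_D(\tau,\lambda)})=\Tr_{R^{\tau,\lambda,\ds}/\Lambda}(f)\]
for every discrete series inertial type $\tau$, every $\lambda$, and either choice of $\sigma_D(\tau)$. Its norm is at most one. Moreover, \cite[Conjecture 5.3]{GG} holds.
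\end{cor}

\begin{proof}
By \cite[Theorem 3.3]{GG}, $m(\sigma_D(\tau),\cdot)$ is the indicator function of the discrete series type $\ft$ with inertial type $\tau$. For this type we have $R^{\ft,\lambda}=R^{\tau,\lambda,\ds}$. The characters $\chi_{\sigma_D(\tau,\lambda)}$ span $\cC(\cO_D^\times)$, which is dense in the continuous class functions. So the first assertions follow from Theorem~\ref{thm:main}(1).

For the last, take Hilbert--Samuel multiplicities in Theorem~\ref{thm:main}(2). The resulting functional has integer values, since every irreducible mod $p$ representation of $\cO_D^\times$ is a character and lifts to a type.
\end{proof}

\begin{cor}\label{cor:weights}
Let $N_0$ be the exponent of $\GL_n(\cO_K/p)$, and let $m\ge1$. If $\lambda\equiv\lambda'\bmod N_0p^{m-1}$, then for every $\rhobar$, every type $\ft$ and every normalisation,
\[\Tr_{R^{\ft,\lambda}/\Lambda}\equiv\Tr_{R^{\ft,\lambda'}/\Lambda}\pmod{p^m}.\]
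\end{cor}

\begin{proof}
Let $P$ be the characteristic polynomial of $g\in\bK$. By the Weyl character formula, $\chi_\lambda(g)=\prod_\kappa\kappa(d_\kappa)$. Here $d_\kappa$ is the determinant of the elements $X^{\lambda_{\kappa,i}+n-i}$ in the basis $X^{n-1},\dots,1$ of $\cO_K[X]/(P)$. In this ring $X^{N_0p^{m-1}}\equiv1\bmod p^m$. Hence $\chi_\lambda\equiv\chi_{\lambda'}\bmod p^m$ on $\bK$. Now apply Theorem~\ref{thm:main}(1) to $\Phi=\chi_{\sigma_\ft}(\chi_\lambda-\chi_{\lambda'})$.
\end{proof}

\begin{rem}
The two rings in Corollary~\ref{cor:weights} may have different ranks over $\Lambda$. So the congruence cannot in general come from an isomorphism of the rings modulo $p^m$. This is why the results are stated in terms of trace maps.
\end{rem}

\begin{rem}
It is natural to ask whether $\|\Phi\|_\orb$ equals the supremum of $|\Tr_\Phi(f)|$ over all $\rhobar$, $\Lambda$ and $f$. This would say that Theorem~\ref{thm:main} accounts for every linear congruence between trace maps which holds for all $\rhobar$. For $n=1$ it follows from local class field theory. We have not proved it for $n>1$.
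\end{rem}

\end{document}
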